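\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\coCF}{\textit{coCF}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\vA}{\mathsf{A}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}

\title{Linear groups with context-free co-word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finitely generated group is \emph{co-context-free} if the words representing its non-trivial elements form a context-free language. We determine all co-context-free linear groups in characteristic zero. They are the finitely generated groups which virtually embed in a finite direct product of free groups and copies of $\ZZ\wr\ZZ$. In particular, Lehnert's conjecture holds for linear groups in characteristic zero. Our method extracts from an arbitrary grammar a family of submonoids which can be used like point stabilizers. It also shows that in every co-context-free group the centralizers of elements of infinite order virtually split, and that torsion-free abelian subgroups are free abelian.
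\end{abstract}

\section{Introduction}
Let $X=X^{-1}$ be a finite generating set of a group $G$. The \emph{co-word problem} of $G$ consists of the words over $X$ whose value is not $1$. If this language is context-free, $G$ is called \coCF. The groups for which the complementary language is context-free are the virtually free groups, by the work of Muller, Schupp and Dunwoody \cite{MS,Dun}. One would like to have an equally explicit description of the \coCF\ groups.

The class was introduced by Holt, Rees, R\"over and Thomas \cite{HRRT}. They proved that membership does not depend on $X$, and that it passes to finitely generated subgroups, finite index overgroups, direct products and wreath products with virtually free top group. Their non-examples include the polycyclic groups which are not virtually abelian, and most Baumslag--Solitar groups. Lehnert and Schweitzer \cite{LS} then showed that Thompson's group $V$ is \coCF. Lehnert's conjecture \cite{Leh}, in the form given to it in \cite{BMN}, says that every \coCF\ group embeds in $V$.

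Much has been learned about subgroups of $V$. Centralizers are described in \cite{Cent}. The group $\ZZ^2*\ZZ$ is excluded in \cite{BS}, and this leads to the list of right-angled Artin groups in $V$ \cite{CH}. Recent work describes the Schreier graphs of subgroups of $V$ and derives new obstructions from them \cite{HSZ,BDPR,Jas}. All these arguments use the action on the Cantor set, and a non-deterministic automaton does not come with an action. Far fewer restrictions are available for \coCF\ groups in general; see \cite{HRRT,BBIP}.

We solve the classification problem for linear groups in characteristic zero.

\begin{theorem}\label{main}
Let $G$ be a finitely generated linear group over a field of characteristic zero. The following are equivalent.
\begin{enumerate}
\item $G$ is \coCF.
\item $G$ embeds in $V$.
\item A subgroup of finite index in $G$ embeds in $F_2^{\,m}\times(\ZZ\wr\ZZ)^m$ for some $m$.
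\end{enumerate}
If $G$ has no subgroup isomorphic to $\ZZ\wr\ZZ$, the factors $\ZZ\wr\ZZ$ in (3) can be omitted.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item A finitely generated subgroup of $\GL_d(\overline{\QQ})$ is \coCF\ if and only if it virtually embeds in a finite direct product of free groups.
\item A finitely generated Zariski dense subgroup of a connected almost simple complex algebraic group is \coCF\ if and only if it is virtually free.
\end{enumerate}
\end{corollary}

The first part covers all finitely generated subgroups of arithmetic groups, Coxeter groups and right-angled Artin groups. The second part excludes, for instance, the fundamental groups of closed hyperbolic manifolds of dimension at least two. No finite presentation is assumed.

Most of the proof works for an arbitrary \coCF\ group, and it gives the following.

\begin{theorem}\label{general}
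Let $G$ be a \coCF\ group.
\begin{enumerate}
\item If $f\in G$ has infinite order, then its centralizer has a subgroup of finite index of the form $\langle f\rangle\times H$.
\item Let $A\le G$ be torsion-free abelian. Then the normalizer of $A$ acts on a set $\Lambda$ such that $A$ embeds equivariantly in the permutation module $\ZZ[\Lambda]$. In particular $A$ is free abelian.
\end{enumerate}
\end{theorem}

In Section~\ref{defs} we define \emph{complete monoids}. Their unit groups are our substitute for stabilizers of points in the Cantor set. Section~\ref{isolate} contains the combinatorial lemma which produces them. In Section~\ref{lines} we attach finitely many complete monoids to each element of infinite order. They play the part of the attracting and repelling points of an element of $V$. Theorem~\ref{general} is proved in Section~\ref{central}, and Theorem~\ref{main} in Sections~\ref{simple} and~\ref{linear}.

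Several ideas are borrowed. Reading a derivation tree as a triangulation is due to Muller and Schupp \cite{MS}, and the counting of marked letters to Ogden \cite{Ogd}. Producing a relation from an element which is trivial near attracting and repelling points follows Bleak and Salazar-D\'iaz \cite{BS}. The compactness arguments are those customary for confined subgroups, which are applied to $V$ in \cite{BDPR}.

Groups act on the right. We write $M^p=p^{-1}Mp$ and $[x,y]=x^{-1}y^{-1}xy$.

\section{Definition of arcs and complete monoids}\label{defs}
Until the end of Section~\ref{simple}, $G$ is a non-trivial \coCF\ group. Fix a grammar in Chomsky normal form for its co-word problem, with $\nu$ variables. For a variable $\vA$, let $[\vA]\subseteq G$ be the set of values of the words derived from $\vA$.

Paths are taken in the Cayley graph of $(G,X)$ unless another generating set is named. A path with $n$ edges has $n+1$ \emph{positions}, and different positions may carry the same vertex. A \emph{loop} is a closed path $\omega$ of positive length $|\omega|$, based at any vertex. The path $\omega^\infty$ repeats $\omega$ in both directions, and the copies of $\omega$ in it are its \emph{turns}.

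Suppose that the label of a path has a derivation tree, with any variable at the root. We identify each node with the subpath which it derives. Every interior position of the path is the point at which exactly one node splits into its two children. If the node $x$ has variable $\vA$ and runs from $p$ to $q$, put
\[\Sigma(x)=p\,[\vA]\,q^{-1}.\]
This set contains $1$. If $x$ has left child $y$ and right child $z$, then
\begin{equation}\label{sub}
\Sigma(y)\Sigma(z)\subseteq\Sigma(x),\qquad\text{and so}\qquad \Sigma(y),\Sigma(z)\subseteq\Sigma(x).
\end{equation}

A \emph{monoid} always means a submonoid $M$ of $G$. Its group of units is $M^\times=M\cap M^{-1}$. When $M$ is understood, a \emph{coset} is a set $M^\times p$.

\begin{definition}
A triple $(p,\vA,q)$ is an \emph{$M$-chord} if $1\in p[\vA]q^{-1}\subseteq M$. In this case $p$ and $q$ are \emph{$M$-adjacent} to each other, and a path from $p$ to $q$ whose label is derived from $\vA$ is an \emph{$M$-arc}.
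\end{definition}

By \eqref{sub}, all nodes in the derivation tree of an $M$-arc are $M$-arcs.

\begin{lemma}\label{exchange}
If $(p,\vA,q)$ and $(p',\vA,q')$ are $M$-chords, then $M^\times p=M^\times p'$ if and only if $M^\times q=M^\times q'$. Hence the vertices $M$-adjacent to some vertex of a given coset lie in at most $2\nu$ cosets.
\end{lemma}
\begin{proof}
Since $p'^{-1}q'\in[\vA]$, we have $(pp'^{-1})(q'q^{-1})\in M$. Likewise $(p'p^{-1})(qq'^{-1})\in M$. So $pp'^{-1}$ is a unit if and only if $q'q^{-1}$ is.
\end{proof}

\begin{definition}
A monoid $M$ \emph{$\beta$-covers} a loop $\omega$ if some subpath of $\omega^\infty$ containing a turn can be divided into $M$-arcs, in such a way that the division points in the interior of this turn lie in at most $\beta$ cosets. We call $M$ \emph{complete} if there is a $\beta\ge1$ such that $M$ $\beta$-covers every loop.
\end{definition}

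Give the set of monoids the compact topology induced from $\{0,1\}^G$. Whether $M$ $\beta$-covers $\omega$ depends monotonically on finitely many statements, namely ``$(p,\vA,q)$ is an $M$-chord'' and ``$pq^{-1}\in M^\times$'' for vertices $p,q$ of $\omega$. Each of them is a closed condition on $M$ and persists when $M$ is enlarged. The same therefore holds for $\beta$-covering $\omega$. Moreover $M$ $\beta$-covers $p\omega$ if and only if $M^p$ $\beta$-covers $\omega$. Thus the monoids which $\beta$-cover every loop form a compact, conjugation invariant space $\mathcal M_\beta$.

\section{Long derivations contain large monoids}\label{isolate}
A derivation may match one part of a word against a distant part, and then it says little about either of them. The next lemma constructs a word in which prescribed loops are protected from this.

\begin{lemma}\label{iso}
Let $\mathcal C,\mathcal D$ be finite non-empty sets of loops, and let $\ell$ be the largest length in $\mathcal C$. There is a finite set $U\subseteq G$ such that for every $\mu$ there is a loop $e$ based at $1$, with vertices in $U$, which has the following property.

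Suppose that a path $uev$ has a derivation tree with root $x_0$, and that at most $\mu$ positions outside $e$ are ends of nodes whose other end is in $e$. Then $\Sigma(x_0)$ contains a monoid which $6\nu$-covers every loop in $\mathcal C$, or $6\nu\ell$-covers every loop in $\mathcal D$.
\end{lemma}
\begin{proof}
For each $\omega\in\mathcal C\cup\mathcal D$ choose a \emph{stem}, a path from $1$ to the base point of $\omega$. Let $U$ be the set of vertices on these loops and stems. Let $\omega^{[k]}$ consist of the stem, the \emph{block} $\omega^k$, and the stem reversed. Put
\[e=\delta_1^{[k_1]}\gamma_1^{[l_1]}\cdots\delta_T^{[k_T]}\gamma_T^{[l_T]},\]
where the pairs $(\gamma_i,\delta_i)$ run through $\mathcal C\times\mathcal D$ in each of $2^{3\nu(|U|+\mu)^2+1}$ consecutive \emph{rounds}. Choose first $k_1,\dots,k_T$ and then $l_T,\dots,l_1$, in this order, such that
\[k_i>2(\mu+i+a_i),\qquad l_i>2(\mu+b_i).\]
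Here $a_i$ counts the positions of $e$ on all stems and on the $\delta$-blocks of index less than $i$. The number $b_i$ counts the positions on all stems, on all $\delta$-blocks, and on the $\gamma$-blocks of index greater than $i$.

\textbf{Step 1:} Construction of the monoid.

Mark the first edge of every round. Descend from the root, always to a child with at least half of the marks. Marks are lost at no fewer than $3\nu(|U|+\mu)^2+1$ steps. Consider the nodes reached by the first, fourth, seventh, \dots\ of these steps. Each contains some but not all edges of $e$, so it has an end in $e$. Record its variable. For each of its ends, record the vertex if the end is in $e$, and the position otherwise. There are at most $\nu(|U|+\mu)^2$ records, so two of the nodes, $x\supset x'$, have the same record.

Call the nodes from $x$ down to $x'$ the \emph{spine}. Since $\Sigma(x)=\Sigma(x')$, all spine nodes have the same set $\Sigma$ by \eqref{sub}. At least three marks of $x$ lie outside $x'$, and two of them lie on the same side. The part $\Pi$ of $x$ on that side of $x'$ contains a whole round. Put
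\[M=\{h: h\Sigma\subseteq\Sigma\}\quad\text{or}\quad M=\{h:\Sigma h\subseteq\Sigma\},\]
according as $\Pi$ is on the left or on the right. Then $M\subseteq\Sigma\subseteq\Sigma(x_0)$. By \eqref{sub}, every node contained in $\Pi$ is an $M$-arc.

Suppose that two spine nodes have the same variable, and the same vertex at the end away from $\Pi$. Then their ends in $\Pi$ lie in the same coset. Indeed, $p[\vA]q^{-1}=\Sigma=p'[\vA]q^{-1}$ gives $p'p^{-1}\Sigma=\Sigma$, and $p[\vA]q^{-1}=\Sigma=p[\vA]q'^{-1}$ gives $\Sigma qq'^{-1}=\Sigma$.

\textbf{Step 2:} A criterion for covering.

Let $\sigma=\omega^k$ be a block in $\Pi$. The maximal nodes contained in $\sigma$ divide it into $M$-arcs. Let $b$ be an interior division point. The node which splits at $b$ is not contained in $\sigma$, so one of its children joins $b$ to a position outside $\sigma$. Choose such a child. We call it the \emph{link} of $b$, and its other end the \emph{partner} of $b$.

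A link is an $M$-arc going left, an $M$-arc going right, or a spine node. By Lemma~\ref{exchange} and Step~1, the division points whose partners carry one given vertex lie in at most $3\nu$ cosets. We claim:
\begin{quote}
$(*)$ Suppose that all partners lie in at most $J$ disjoint intervals of positions, each carrying at most $\kappa$ different vertices. If $k>2J$, then $M$ $6\nu\kappa$-covers $\omega$.
\end{quote}
The links going right all contain the last edge of $\sigma$, so they are nested. Their partners move monotonically with $b$ and change interval fewer than $J$ times. The same holds for the links going left. So there is a turn within which no change occurs. The partners of its interior division points carry at most $2\kappa$ vertices, and $(*)$ follows.

\textbf{Step 3:} The alternative.

Assume that $M$ does not $6\nu$-cover some $\gamma\in\mathcal C$, and let $\delta\in\mathcal D$. Choose $i$ in the round inside $\Pi$ with $(\gamma_i,\delta_i)=(\gamma,\delta)$.

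No node starts inside the $i$th $\delta$-block and contains the $i$th $\gamma$-block. Such a node would contain all links of that $\gamma$-block, leaving at most $\mu+b_i$ positions for the partners. Then $(*)$ with $\kappa=1$ would contradict the choice of $\gamma$.

So every partner for the $i$th $\delta$-block lies in one of the first $i$ $\gamma$-blocks, or is one of at most $\mu+a_i$ further positions. A $\gamma$-block carries at most $\ell$ vertices. By $(*)$, $M$ $6\nu\ell$-covers $\delta$.
\end{proof}

\begin{corollary}\label{top}
Let $c_0,c_1$ be loops, $\beta_0=6\nu$ and $\beta_1=6\nu|c_0|$. For every $g\neq1$ there are $i\in\{0,1\}$ and a monoid $M$ with $g\notin M^\times$ such that every conjugate of $M$ $\beta_i$-covers $c_i$.
\end{corollary}
\begin{proof}
Let $v$ be a path from $1$ to $g$. Let $\mathcal C$ and $\mathcal D$ consist of the translates of $c_0$ and of $c_1$ by elements of length at most $n$, and let $\mu=|v|$. The path $ev$ has a derivation from the start symbol, with $\Sigma(x_0)=G\setminus\{g^{-1}\}$. Lemma~\ref{iso} gives a monoid not containing $g^{-1}$. The same alternative of the lemma occurs for infinitely many $n$. Take a limit point of the corresponding monoids.
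\end{proof}

\section{Elements of infinite order}\label{lines}
Let $f\in G$ have infinite order. We call a monoid $M$ \emph{$f$-aperiodic} if $M^\times\cap\langle f\rangle=1$. Fix a word of length $m$ for $f$, and let $f_i$ be the value of its prefix of length $i$. The \emph{line} of $f$ is the path with vertices
\[\pi(jm+i)=f^jf_i\qquad(j\in\ZZ,\ 0\le i<m).\]
The argument of $\pi$ is called the \emph{height}.

\begin{lemma}\label{short}
There is a $C\ge1$, and for every $n$ there is a $D\ge1$, such that the following holds for heights in $[-mn,mn]$ whenever $f^D\notin M^\times$.
\begin{enumerate}
\item Each coset contains $\pi(h)$ for at most $m$ heights $h$.
\item If $\pi(h)$ and $\pi(h')$ are $M$-adjacent, then $|h-h'|\le C$.
\end{enumerate}
If $M$ is $f$-aperiodic, both statements hold for all heights.
\end{lemma}
\begin{proof}
For (1) it suffices that $(2n)!$ divides $D$. For (2), let $(f^jf_i,\vA,f^{j+y}f_{i'})$ be an $M$-chord. Then $y$ belongs to
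\[Y=\{y'\in\ZZ: f_i^{-1}f^{y'}f_{i'}\in[\vA]\},\]
and $f^{y'-y}\in M$ for all $y'\in Y$. If $Y$ contains elements $y_-<y<y_+$, then $f^{(y_+-y)(y-y_-)}\in M^\times$. There are finitely many quadruples $(\vA,i,i',y)$ with $|y|\le2n$, so a suitable $D$ excludes this. Then $y$ is the least or the greatest element of one of finitely many sets $Y$. This bounds $|y|$ independently of $n$ and $M$.
\end{proof}

The next lemma contains all the geometry that we need. Boundedly many cosets suffice to separate the two ends of the line, and they can be placed anywhere along it.

\begin{lemma}\label{sep}
Let $M$ be complete and $f$-aperiodic, and let $S$ be a finite generating set of $G$. There are an integer $\Delta$ and sets $\Omega_i\subseteq G$, $i\in\ZZ$, with the following properties. Each $\Omega_i$ is a union of at most $\Delta$ cosets. Each element of $G$ lies in at most $\Delta$ of the $\Omega_i$. If $a<i-\Delta$ and $b>i+\Delta$, then every path from $f^b$ to $f^a$ in the Cayley graph of $(G,S)$ meets $\Omega_i$.
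\end{lemma}
\begin{proof}
It suffices to treat $S=X$. For general $S$, write the elements of $S^{\pm1}$ as words over $X$, let $P$ be the set of values of their prefixes, and replace $\Omega_i$ by $\Omega_iP^{-1}$.

Let $M\in\mathcal M_\beta$ and $L=(\beta m+2)(2C+1)$. Let $W_i$ be the segment of the line with heights in $[im,im+L]$. Let $\Omega_i$ be the union of the cosets which contain a vertex $M$-adjacent to a vertex of $W_i$. By Lemmas~\ref{exchange} and~\ref{short}, the first two properties hold for some $\Delta\ge L$.

Suppose that a path $\gamma$ from $f^b$ to $f^a$ misses $\Omega_i$. Let $\omega$ follow the line from $f^a$ to $f^b$ and return along $\gamma$. In a $\beta$-covering of $\omega$, at most $\beta m$ positions of $W_i$ are division points. So some $M$-arc in $\omega^\infty$ contains a subpath of length $2C+1$ of a copy of $W_i$. Take a shortest such arc. It splits at an interior position of that subpath, of height $h$ say.

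Both ends of the arc are $M$-adjacent to $\pi(h)$. So they are not on $\gamma$, and their heights differ from $h$ by at most $C$. As the arc is longer than $2C$, one of its children reaches another turn. Suppose this is the right child; the other case is symmetric. It contains the part of one copy of $W_i$ above height $h$, and the part of the next copy below height $h-C$. These parts have total length at least $L-C$, so one of them has length at least $2C+1$. This contradicts the choice of the arc.
\end{proof}

\begin{proposition}\label{types}
There are $a\ge1$ and a finite set $\Xi(f)$ of complete monoids, all normalized by $f^a$, with the following property. For every $\beta$ there are a loop $c$ and an integer $D\ge1$ such that, if $M$ $\beta$-covers $c$ and $f^D\notin M^\times$, then there are $N\in\Xi(f)$ and $\varepsilon=\pm1$ with
\[f^{\varepsilon ak}\,s\,f^{-\varepsilon ak}\in M^\times\qquad\text{for all $s\in N^\times$ and all $k\ge k_0$.}\]
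The bound $k_0$ depends on $s$ and $\beta$, but not on $M$.
\end{proposition}
\begin{proof}
\textbf{Step 1:} Definition of $\Xi(f)$.

A \emph{type} is a triple $\theta=(\vA,i,d)$ with $0\le i<m$ and $|d|\le C$. Put $\Sigma_\theta=\pi(i)[\vA]\pi(i+d)^{-1}$, and let $M_\theta$ be the monoid generated by $\Sigma_\theta$. A node $x$ with variable $\vA$ from height $jm+i$ to height $jm+i+d$ is said to have type $\theta$. It satisfies $\Sigma(x)=f^j\Sigma_\theta f^{-j}$.

Call $\theta$ \emph{contracting} if $f^b\Sigma_\theta f^{-b}\subseteq\Sigma_\theta$ for some $b\ne0$. After passing to multiples, we may take $b=\varepsilon_\theta a$ with $\varepsilon_\theta=\pm1$ and one $a\geq1$ for all contracting types. For contracting $\theta$, the increasing union
\[N_\theta=\bigcup_{k\ge0}f^{-\varepsilon_\theta ak}M_\theta f^{\varepsilon_\theta ak}\]
is a monoid normalized by $f^a$. So the conjugates of the $N_\theta$ by powers of $f$ form a finite set $\Xi_0$. Let $\Xi(f)$ consist of its complete members.

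Choose a finite non-empty set $\mathcal C$ of loops such that each incomplete member of $\Xi_0$ fails to $6\nu$-cover one of them. Let $\ell$ be the largest length in $\mathcal C$. Choose $\mathcal D$ in the same way with $6\nu\ell$ in place of $6\nu$. Let $U$ and $e$ be given by Lemma~\ref{iso}, with $\mu=4\nu m|U|$.

\textbf{Step 2:} A contracting type occurs.

Fix $L$ with $L/(2C)-1$ greater than the number of types. Let $c$ run through $e$, up the line to $f^n$, through $f^ne$, and down the line to $1$. Here $n$ is large in terms of $\beta$, and $D$ is given by Lemma~\ref{short}. Suppose that $M$ $\beta$-covers $c$ and $f^D\notin M^\times$.

Call a height in $[0,mn]$ \emph{bad} if its vertex lies in one of the cosets of division points of the covered turn, or is $M$-adjacent to a vertex of $U\cup f^nU$. At most $m(\beta+4\nu|U|)$ heights are bad. So, if $n$ was chosen large enough, there is an interval of length $L$ in $(0,mn)$ without bad heights. A \emph{crossing} is a subpath of $c^\infty$ which runs along the line through this interval, upwards or downwards.

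Some $M$-arc in $c^\infty$ contains a crossing. Take a shortest one. It splits inside the crossing, and neither child contains a crossing. One child contains at least half of this crossing. We assume that it is the right child; the other case is symmetric. Descend from it to the last edge of the crossing. The initial points of the nodes on the way advance along the crossing in steps of at most $C$, by Lemma~\ref{short}. So we find at least $L/(2C)-1$ nested nodes whose initial points are distinct, and are more than $C$ away from the end of the crossing.

The initial point of such a node is not bad. Hence its terminal point lies on the line, and the two heights differ by at most $C$. The node therefore passes through the next copy of $e$. Since it contains no crossing, it ends on the following run along the line. So it has a type, and it has the form $u\,(oe)\,v$, where $o\in\{1,f^n\}$ and $u,v$ are monotone segments of the line.

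Two of these nodes have the same type $\theta$. They are nested and start at different heights, so $\theta$ is contracting by \eqref{sub}. Let $x$ be one of them. For some $j$ with $0\le j\le n$ we have
\[\Sigma(x)=f^j\Sigma_\theta f^{-j}\subseteq M.\]

\textbf{Step 3:} The monoid $N=f^jN_\theta f^{-j}$ is complete.

All nodes below $x$ are $M$-arcs. At most $2\nu m|U|$ heights in $[0,mn]$ have a vertex $M$-adjacent to a vertex of $oU$, and each occurs at most once in $u$ and once in $v$. So Lemma~\ref{iso} applies to the translate of $x$ by $o^{-1}$. The monoid which it gives is contained in $\Sigma(x)^o\subseteq N^o$. Since $N^o\in\Xi_0$, the choice of $\mathcal C$ and $\mathcal D$ shows that $N^o$ is complete. Thus $N\in\Xi(f)$.

If $s\in N^\times$, then for all large $k$ the elements $f^{\varepsilon_\theta ak}s^{\pm1}f^{-\varepsilon_\theta ak}$ lie in $f^jM_\theta f^{-j}\subseteq M$. For fixed $\beta$ there are finitely many pairs $(\theta,j)$, so $k_0$ can be chosen independently of $M$.
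\end{proof}

A complete monoid covers every loop, so we obtain in particular:
\begin{equation}\label{weak}
\parbox{0.85\textwidth}{If $M$ is complete and $f$-aperiodic, there is an $N\in\Xi(f)$ such that every element of $N^\times$ is conjugate by a power of $f$ to an element of $M^\times$.}
\end{equation}

We now show that a common unit of the members of $\Xi(f)$ gives a relation in $G$. For elements $s,t$ put $s_j=t^{-j}st^j$ and
\[\mathsf w(s,t)=[s_0s_1^{-1},\,s_2s_3^{-1}]^3.\]
This word is non-trivial in the free group on $s,t$.

\begin{proposition}\label{law}
\begin{enumerate}
\item If $s\in N^\times$ for all $N\in\Xi(f)$, then there is a $D\geq1$ such that $\mathsf w(s,f^{Dl})=1$ for all $l\ge1$.
\item Some member of $\Xi(f)$ is $f$-aperiodic.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $s$ be as in (1). Let $c_0$ be the loop of Proposition~\ref{types} for $\beta_0=6\nu$, and $c_1$ the loop for $\beta_1=6\nu|c_0|$. For each $g\ne1$ take a monoid $M$ as in Corollary~\ref{top}. Then $G$ acts faithfully on the disjoint union of the coset spaces $M^\times\backslash G$.

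Apply Proposition~\ref{types} to all conjugates of all these monoids. We get one positive power $t_0$ of $f$ such that, for every point $x$ moved by $t_0$, the element $s$ fixes $xt_0^k$ for all $k\ge1$ or for all $k\le-1$. If $x$ is also moved by $s$, apply this to $xt_0$ and $xt_0^{-1}$. It follows that $s$ fixes $xt_0^k$ whenever $|k|\ge2$. So $t=t_0^{2l}$ satisfies:
\begin{quote}
$(**)$ If $s$ and $t$ both move $x$, then $s$ fixes $xt^k$ for all $k\neq0$.
\end{quote}

Write $\supp s=P\sqcup W$, where $P$ consists of the points of $\supp s$ fixed by $t$. By $(**)$ the sets $P$ and $W_j=Wt^j$ are pairwise disjoint, and $\supp s_j=P\cup W_j$. So $b=s_0s_1^{-1}$ is supported in $P\cup W_0\cup W_1$, and $b'=s_2s_3^{-1}$ in $P\cup W_2\cup W_3$.

For $x\in P$ we have $xs_j=xst^j$. If $xs\in P$, then $b$ and $b'$ fix $x$. If $xs\in W$, then $xb$, $xb^{-1}$, $xb'$, $xb'^{-1}$ lie in $W_0,W_1,W_2,W_3$ respectively. Thus $I=\supp b\cap\supp b'$ is moved off $\supp b'$ by $b^{\pm1}$, and off $\supp b$ by $b'^{\pm1}$. It follows that $[b,b']$ acts as the $3$-cycle $x\mapsto xb'\mapsto xb\mapsto x$ for each $x\in I$, and fixes all points outside $I\cup Ib\cup Ib'$. This proves (1).

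If (2) fails, we may take for $s$ a non-trivial power of $f$. Then $s$ commutes with $t$, and by $(**)$ no point is moved by both. A non-trivial common power of $s$ and $t$ then acts trivially, a contradiction.
\end{proof}

\section{Centralizers and abelian subgroups}\label{central}
\begin{proof}[Proof of Theorem~\ref{general}]
\textbf{Step 1:} If $M$ is complete and $f$-aperiodic, and $H=M^\times\cap C_G(f)$, then $\langle f\rangle\times H$ has finite index in $C_G(f)$.

Apply Lemma~\ref{sep} with a generating set containing $f$. The set $\Omega_0\cap C_G(f)$ is a finite union of right cosets of $H$. If the index is infinite, there is a $c\in C_G(f)$ with $\langle f\rangle c\cap\Omega_0=\emptyset$. Let $\gamma$ be a path from $1$ to $c$. By aperiodicity, $f^n\gamma$ and $f^{-n}\gamma$ miss $\Omega_0$ for large $n$. Follow $f^n\gamma$, then the vertices $cf^i=f^ic$ from $i=n$ to $i=-n$, and then $f^{-n}\gamma$ backwards. This path from $f^n$ to $f^{-n}$ misses $\Omega_0$, which is impossible.

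By Proposition~\ref{law}(2) such a monoid $M$ exists. So part (1) is proved.

\textbf{Step 2:} Part (2).

Let $M$ be a complete monoid which is $a$-aperiodic for some $a\in A\setminus\{1\}$. By Step~1, $A/(A\cap M^\times)$ has an infinite cyclic subgroup of finite index. Dividing by torsion gives an epimorphism $\lambda_M:A\to\ZZ$, unique up to sign. For $a\neq1$ we have $\lambda_M(a)\ne0$ exactly when $M$ is $a$-aperiodic. Let $\Lambda$ be the set of all $\pm\lambda_M$. The normalizer of $A$ acts on $\Lambda$, since conjugates of complete monoids are complete.

Let $a\ne1$. By Proposition~\ref{law}(2), $\lambda(a)\ne0$ for some $\lambda\in\Lambda$. If $\lambda_M(a)\ne0$, then \eqref{weak} gives an $N\in\Xi(a)$ with $A\cap N^\times\subseteq A\cap M^\times$, because $a$ centralizes $A$. So $N$ is $a$-aperiodic and $\lambda_M=\pm\lambda_N$. Hence only finitely many $\lambda\in\Lambda$ are non-zero on $a$, and $a\mapsto(\lambda(a))_{\lambda\in\Lambda}$ is an equivariant embedding of $A$ in $\ZZ[\Lambda]$.
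\end{proof}

The transfer of the projection $\langle f\rangle\times H\to\langle f\rangle$ is a homomorphism $C_G(f)\to\ZZ$ which does not kill $f$. Consequently:
\begin{equation}\label{transfer}
\text{if $E\le G$ centralizes an element $f$ of infinite order, then $f\notin[E,E]$.}
\end{equation}
The following lemma will be used to bound the orbits in $\Lambda$.

\begin{lemma}\label{plane}
Let $\chi:G\to\ZZ^2$ be an epimorphism. Let $s\in\ker\chi$ have infinite order and centralize $[G,G]$. If $M$ is complete and $s$-aperiodic, then $\chi(M^\times)\ne0$.
\end{lemma}
\begin{proof}
Suppose that $\chi(M^\times)=0$. Choose $u,v$ with $\chi(u)=(1,0)$ and $\chi(v)=(0,1)$. Apply Lemma~\ref{sep} to $f=u$ and a generating set containing $u,v,s$. For large $b$ put $k_r=u^bv^ru^{-b}v^{-r}$. These elements commute with $s$. The number of elements
\[s^j,\qquad s^ju^bv^h,\qquad s^jk_rv^h\qquad(0\le j,h,r\le\Delta+1)\]
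is bounded independently of $b$. So some $\Omega_i$ with $\Delta<i<b-\Delta$ contains none of them.

The set $\chi(\Omega_i)$ has at most $\Delta$ elements. Choose $r\in[1,\Delta+1]$ such that it misses $\ZZ\times\{r\}$. The cosets $M^\times s^ju^h$, for $j,h\in\ZZ$, are pairwise distinct. Choose $j\in[1,\Delta+1]$ such that $s^j\langle u\rangle$ misses $\Omega_i$. The path starting at $u^b$ with label
\[v^ru^{-b}v^{-r}\cdot s^j\cdot v^ru^bv^{-r}\cdot u^{-b}\cdot s^{-j}\]
passes through $k_r$, $s^jk_r$, $s^ju^b$ and $s^j$, and ends at $1$. By our three choices it misses $\Omega_i$. This contradicts Lemma~\ref{sep}.
\end{proof}

\section{Quotients in simple algebraic groups}\label{simple}
Let $\mathbf S$ be a connected simple complex algebraic group with trivial centre. Call an element of $\mathbf S$ \emph{generic} if it generates a Zariski dense subgroup of a maximal torus. We use two theorems about a Zariski dense subgroup of $\mathbf S$. By Tits \cite[Theorem~3]{Tits}, it contains a Zariski dense free subgroup of rank two. By Prasad and Rapinchuk \cite[Theorem~9.6 and the surrounding discussion]{PR}, it contains a generic element.

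We also need the standard fact that in a finite colouring some colour class is piecewise syndetic.

\begin{lemma}\label{colour}
In every finite colouring of $G$ there are a colour class $W$ and a finite set $\Phi\subseteq G$ such that every finite $R\subseteq G$ has a translate $Rp\subseteq\Phi W$.
\end{lemma}
\begin{proof}
Take a minimal union $Y$ of colour classes which contains a right translate of every finite set, and a class $W\subseteq Y$. Some finite set $\Psi$ has no right translate in $Y\setminus W$. If $\Psi Rp\subseteq Y$, then $Rp\subseteq\Psi^{-1}W$.
\end{proof}

\begin{proposition}\label{free}
Let $\varphi:G\to\mathbf S$ be a homomorphism with kernel $K$, whose image $Q$ is torsion-free and Zariski dense. If some $z\in G\setminus K$ centralizes $K$, then $Q$ is free.
\end{proposition}
\begin{proof}
Suppose not. By the theorems of Grushko and Stallings \cite{Sta}, a finitely generated torsion-free group is a free product of a free group and finitely many one-ended groups. So $Q$ has a finitely generated one-ended subgroup $T$.

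\textbf{Step 1:} $M^\times\not\subseteq K$ for every complete monoid $M$.

Suppose that $M^\times\subseteq K$. Choose $f$ with $1\neq\varphi(f)\in T$. Apply Lemma~\ref{sep} with a generating set containing $z$ and lifts of generators of $T$. The set $\Omega=\varphi(\Omega_0)$ is finite. So all but finitely many vertices of the Cayley graph of $T$ lie in one component of the complement of $\Omega$. Since $T$ is not virtually cyclic, this component has a vertex $p$ with $p\langle\varphi(z)\rangle\cap\Omega=\emptyset$.

For large $n$, join $\varphi(f)^n$ and $\varphi(f)^{-n}$ to $p$ inside this component. Lift the two paths to paths from $f^n$ to $p_1$ and from $f^{-n}$ to $p_2$. Then $k=p_1^{-1}p_2\in K$, so $k=z^jkz^{-j}$ for all $j$. Fix a word for $k$. For large $j$, the path from $p_1$ to $p_2$ with label $z^jkz^{-j}$ has image disjoint from $\Omega$. We have joined $f^n$ to $f^{-n}$ outside $\Omega_0$, a contradiction.

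\textbf{Step 2:} For complete monoids $M_1,\dots,M_n$, the group $\varphi(M_1^\times\cap\dots\cap M_n^\times)$ is Zariski dense.

For fixed $n$, it is enough to show that these groups are always non-trivial. Indeed, the conditions $s\in\bigcap M_i^\times$, for $s\notin K$, then define an open cover of the compact space $\mathcal M_\beta^n$. So some finite set $S\subseteq G\setminus K$ meets every conjugate of a given intersection. Let $\mathbf B$ be the Zariski closure of the image of this intersection. The closed sets $\{p\in\mathbf S:p\varphi(s)p^{-1}\in\mathbf B\}$, for $s\in S$, cover $Q$. As $\mathbf S$ is irreducible, one of them is $\mathbf S$. So $\mathbf B$ contains a non-trivial conjugacy class, and $\mathbf B=\mathbf S$.

We use induction on $n$, starting from Step~1. Let $n\geq2$, $B=\bigcap_{i<n}M_i^\times$ and $M=M_n$, and suppose that $B\cap M^\times\subseteq K$. By induction, every intersection of $n-1$ unit groups of complete monoids contains an element with generic image. By compactness, a finite set $Z$ of such elements meets every conjugate of $B$.

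For $w\in G$ choose $f_w\in Z\cap B^w$. The monoid $M^w$ is $f_w$-aperiodic, since $B^w\cap(M^w)^\times\subseteq K$. Let $N_w\in\Xi(f_w)$ be given by \eqref{weak} for $M^w$. As $f_w$ normalizes $B^w$, we get
\[B^w\cap N_w^\times\subseteq K.\]
Colour $w$ by the pair $(f_w,N_w)$. There are finitely many colours. Take $W$ and $\Phi$ from Lemma~\ref{colour}. Let $(f,N)$ be the colour of $W$, and let $\mathbf T$ be the maximal torus in which $\langle\varphi(f)\rangle$ is dense.

Suppose that $w,w'\in W$ and $\tau=w^{-1}w'\in N^\times$. Then $B^w$ contains both $f$ and $\tau f\tau^{-1}$. If $a\ge1$ is such that $f^a$ normalizes $N$, then
\[\tau f^a\tau^{-1}f^{-a}\in B^w\cap N^\times\subseteq K.\]
So $\varphi(\tau)$ centralizes $\mathbf T$, which means that $\varphi(\tau)\in\mathbf T$.

By the case $n=1$, Tits' theorem and compactness, there are finitely many pairs $(y,y')$ such that $\varphi(y),\varphi(y')$ freely generate a free group, and every conjugate of $N^\times$ contains one of the pairs. Let $R$ be the union of the balls of radius $|\Phi|$ in the free groups $\langle y,y'\rangle$. Choose $p$ with $Rp\subseteq\Phi W$, and a pair with $F=\langle y,y'\rangle\le pN^\times p^{-1}$.

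Let $x,x'$ lie in the ball of $F$, with $xp,x'p\in hW$ for the same $h\in\Phi$. Then $\tau=p^{-1}x^{-1}x'p$ is as above. So $x^{-1}x'$ belongs to
\[F_0=\{g\in F:\varphi(p^{-1}gp)\in\mathbf T\}.\]
Thus the ball of radius $|\Phi|$ meets at most $|\Phi|$ left cosets of $F_0$. This forces $F_0$ to have finite index in $F$. But $F_0$ is abelian, a contradiction.

\textbf{Step 3:} $\mathbf S$ satisfies a law.

Choose $f\in G$ with generic image, and let $\mathbf T$ be its torus. Let $B$ be the intersection of the groups $N^\times$ for $N\in\Xi(f)$. For $s\in B$, Proposition~\ref{law} gives $\mathsf w(\varphi(s),t)=1$ for a Zariski dense set of $t\in\mathbf T$, hence for all $t\in\mathbf T$. By Step~2, $\varphi(B)$ is dense, so $\mathsf w=1$ on $\mathbf S\times\mathbf T$. The union of the conjugates of $\mathbf T$ is dense, so $\mathsf w=1$ on $\mathbf S\times\mathbf S$. This is impossible, since $\mathbf S$ contains $F_2$.
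\end{proof}

\section{The linear \coCF\ groups}\label{linear}
\begin{proof}[Proof of Theorem~\ref{main}]
The group $V$ contains $F_2$ and $\ZZ\wr\ZZ$, and its finitely generated subgroups are closed under direct products and finite index overgroups; see \cite[Corollary~3]{BB}. So (3) implies (2). By \cite{LS}, (2) implies (1).

Assume (1). We may suppose that $1\neq G\le\GL_d(\CC)$. By \cite[Theorem~6.11]{Rag}, $G$ has a subgroup of finite index in which the eigenvalues of each element generate a torsion-free group. Replace $G$ by it. Now every cyclic subgroup of $G$ has connected Zariski closure, and hence so does every subgroup. In particular the closure $\mathbf G$ of $G$ is connected, and the image of $G$ under any algebraic homomorphism of $\mathbf G$ is torsion-free. Call a group \emph{standard} if it satisfies (3).

Any two abelian normal subgroups $A_1,A_2$ of $G$ commute. Indeed, $[A_1,A_2]$ is central in $A_1A_2$, so it is trivial by \eqref{transfer}. Hence $G$ has a largest abelian normal subgroup $A$. We write $A$ additively and embed it in $\ZZ[\Lambda]$ as in the proof of Theorem~\ref{general}.

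\textbf{Step 1:} $[G,G]$ centralizes $A$.

The closure of $A$ is the product of a torus, which is central in $\mathbf G$, and a vector group $\mathbf U$, on which $\mathbf G$ acts by a linear representation $\rho$. Let $a\in A$, and consider its conjugates by elements of length at most $n$. They have the same component in the torus. Their coordinates in $\mathbf U$ are integer polynomials of degree at most $n+1$ in finitely many fixed complex numbers. So the rank of the group which they generate is bounded by a polynomial in $n$. All these conjugates have supports of the same size in $\Lambda$. Hence the union of their supports has polynomially bounded size.

Choose finitely many elements of $A$ whose components span $\mathbf U$, and let $\Lambda_0$ be the union of their supports. Then $\rho(g)$ is determined by the images under $g$ of the finitely many points of $\Lambda_0$. It follows that $\rho(G)$ has polynomial growth. By the Tits alternative \cite{Tits} it is virtually solvable. Its closure is connected, so the Lie--Kolchin theorem shows that every $g\in[G,G]$ acts unipotently on $\mathbf U$, and hence on $A$.

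If $g$ acts non-trivially, there are $a,b\in A$ with $b\ne0$ such that $g^n$ maps $a$ to $a+nb$ for all $n$. This cannot happen in a permutation module.

\textbf{Step 2:} $\Lambda$ has finitely many orbits, with stabilizers $E_1,\dots,E_r$ such that each $G/E_i$ is abelian of rank at most one.

Put $G_1=C_G(A)$. The group $G/G_1$ is finitely generated abelian. So $G_1^{\mathrm{ab}}$ is a finitely generated module over the Noetherian ring $\ZZ[G/G_1]$. By \eqref{transfer}, $A$ embeds in $G_1^{\mathrm{ab}}$, so $A$ is a finitely generated module. Every $\lambda\in\Lambda$ is non-zero, so its orbit meets the support of one of the generators. Hence there are finitely many orbits. Each stabilizer contains $G_1$ and is therefore normal.

Let $E$ be the stabilizer of $\lambda_M$. If $G/E$ has rank at least two, take an epimorphism $\chi:G\to\ZZ^2$ which kills $E$. The group $M^\times$ normalizes $M$, so it preserves $\{\pm\lambda_M\}$, and $\chi(M^\times)=0$. Any $s\in A$ with $\lambda_M(s)\ne0$ now contradicts Lemma~\ref{plane}.

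\textbf{Step 3:} There is a normal subgroup $K_0$ with $G/K_0$ standard and $K_0\cap A=0$.

For each $E_i$ of infinite index, choose $t_i$ of infinite order modulo $E_i$. The normal subgroup $E_i\rtimes\langle t_i\rangle$ has finite index in $G$. So $E_i^{\mathrm{ab}}$ is a finitely generated $\ZZ[t_i^{\pm1}]$-module. Its quotient $B_i$ by the $\ZZ[t_i^{\pm1}]$-torsion submodule embeds in a free module of finite rank. We obtain a homomorphism
\[\psi_i:E_i\rtimes\langle t_i\rangle\longrightarrow B_i\rtimes\langle t_i\rangle\le(\ZZ\wr\ZZ)^{m_i}.\]
Let $K_0$ be the intersection of $[G,G]$ with the finitely many conjugates of the groups $\ker\psi_i$. Then $G/K_0$ is standard.

Suppose that $K_0\cap A\ne0$. Let $I_i$ be the ideal of $\ZZ[G/G_1]$ generated by the elements $g-1$ with $g\in E_i$. The product $I_1\cdots I_r$ annihilates $\ZZ[\Lambda]$. So the submodule $K_0\cap A$ contains an element $a\neq0$ which is centralized by some $E_i$.

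We claim that the centralizer of $a$ has finite index. This is clear if $E_i$ has finite index. Otherwise $a\in\ker\psi_i$, so some non-zero $P\in\ZZ[t_i^{\pm1}]$ maps $a$ into $[E_i,E_i]$. The image is still centralized by $E_i$, so it is zero by \eqref{transfer}. An element of $\ZZ[\Lambda]$ annihilated by $P$ is supported on finite orbits of $t_i$. Hence a non-trivial power of $t_i$ centralizes $a$, and the claim follows.

Since $\mathbf G$ is connected, $a$ is central in $G$. But $a\in[G,G]$, which contradicts \eqref{transfer}.

\textbf{Step 4:} $G$ is standard.

Let $\mathbf R$ be the largest solvable normal subgroup of $\mathbf G$. If $K_0\cap\mathbf R$ were non-trivial, the last non-trivial term of its derived series would lie in $K_0\cap A$. So $K_0\cap\mathbf R=1$. The group $\mathbf G/\mathbf R$ is a product of simple groups $\mathbf S_j$ with trivial centre. Let $\varphi_j:G\to\mathbf S_j$ be the projections, and choose a minimal set $J$ of indices with
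\[K_0\cap\bigcap_{j\in J}\ker\varphi_j=1.\]
Let $j\in J$. Omitting $j$ from the intersection leaves a non-trivial normal subgroup. It meets $\ker\varphi_j$ trivially and hence centralizes it. By Proposition~\ref{free}, $\varphi_j(G)$ is free. So $G$ embeds in the standard group $G/K_0\times\prod_{j\in J}\varphi_j(G)$, and (3) holds.

Finally, suppose that some $E_i$ has infinite index. An element $a\in A$ whose support meets the $i$th orbit generates a free $\ZZ[t_i^{\pm1}]$-module, so $\langle a,t_i\rangle\cong\ZZ\wr\ZZ$. If $G$ has no such subgroup, then $K_0=[G,G]$, and only free factors are needed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (1) it suffices to see that $\ZZ\wr\ZZ$ is not linear over a number field. Otherwise a subgroup of finite index would be triangularizable, and its commutator subgroup would be unipotent and free abelian of infinite rank. But the logarithm embeds a unipotent abelian group over a number field in a finite-dimensional $\QQ$-vector space.

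For (2), pass to a torsion-free subgroup of finite index which embeds in $F_2^{\,m}\times(\ZZ\wr\ZZ)^m$. Its non-trivial normal subgroups are Zariski dense. No two of them commute, so any two intersect non-trivially. Hence the group embeds in a single factor. As it is not solvable, it is free. Conversely, virtually free groups are \coCF.
\end{proof}

\section{Beyond characteristic zero}
Our proof does not cover linear groups in characteristic $p$, for two reasons. Their abelian normal subgroups may be torsion, and then Theorem~\ref{general} says nothing about them. Also, their images in simple groups need not be virtually torsion-free, which we used to find a one-ended subgroup. We expect that Theorem~\ref{main} remains true there with $(\ZZ/p)\wr\ZZ$ in place of $\ZZ\wr\ZZ$, but we have not proved this.

Sections~\ref{defs} to~\ref{central} make no use of linearity. In Section~\ref{simple} it serves to control centralizers and to supply free subgroups. This suggests a question about non-linear groups: is every \coCF\ group with a finite classifying space virtually a direct product of free groups?

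\end{document}
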